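# A necessary and sufficient condition on the noise for stochastic flows of parabolic evolution equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Banach-valued Wiener processes $W$ for which every parabolic equation $du=(Au+F(u))\,dt+G(u)\,dW$, with Lipschitz drift and smooth bounded or affine diffusion coefficient, generates a random dynamical system. No smoothing property of $G$, no compatibility between $G$ and $A$, and no geometric property of the state space is assumed. For Hilbert-valued noise with covariance $Q$, the condition is $\operatorname{Tr}Q\log(1/Q)<\infty$. In particular, trace-class covariance is not enough.

## 1. Introduction

### The problem

Let $W$ be a two-sided Wiener process in a separable real Banach space $U$. Fix $\alpha\in(1/3,1/2)$. We realize $W$ on the space $\Omega$ of locally $\alpha$-Hölder paths vanishing at $0$, with shifts $\theta_s\omega=\omega(s+\cdot)-\omega(s)$. Let $\mathcal F_t$ be the completed $\sigma$-field generated by the increments before time $t$. Consider the Itô equation
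$$
du=(Au+F(u))\,dt+G(u)\,dW,\qquad u_0=x\in E. \tag{1}
$$
We call it **admissible** if:

- $E$ is a separable Banach space and $A$ generates an analytic $C_0$-semigroup $S$ on $E$;
- $F:E\to E$ is Lipschitz;
- $G:E\to L:=\mathcal L(U,E)$ is $C^3$ with bounded derivatives of orders $1,2,3$, and $G$ is bounded or affine.

A **mild solution** is a continuous adapted process such that, for each $t\ge0$ and $\ell\in E^*$, almost surely
$$
\ell(u_t)=\ell(S_tx)+\int_0^t\ell S_{t-r}F(u_r)\,dr+\int_0^t\ell S_{t-r}G(u_r)\,dW_r. \tag{2}
$$
When $E$ is a Hilbert space, this is the usual mild solution, which exists and is unique [DZ].

Equation (1) **generates a random dynamical system** if there are a shift-invariant set $\Omega_0$ of full measure and a measurable map $\varphi:[0,\infty)\times\Omega_0\times E\to E$ with the following properties. It is continuous in $(t,x)$, each $\varphi(\cdot,\cdot,x)$ is a mild solution, $\varphi(0,\omega,x)=x$, and
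$$
\varphi(s+t,\omega,x)=\varphi(t,\theta_s\omega,\varphi(s,\omega,x))\qquad\text{for all }s,t\ge0,\ \omega\in\Omega_0,\ x\in E.
$$

Itô theory gives an exceptional set for each $x$, and Kolmogorov's criterion cannot combine these sets when $E$ is infinite-dimensional. Whether equations with nonlinear multiplicative noise generate random dynamical systems is a long-standing problem; see the introductions of [GLS2, HN1, EW].

### Previous results

Additive noise and certain linear noises can be treated by transformations or by operator-valued stochastic calculus [Fl, MZZ]. For nonlinear $G$, the best general results we know use pathwise integration, as in [GT]. They require $G$ to be compatible with $A$.

- **Smoothing coefficients.** Garrido-Atienza, Lu and Schmalfuss [GLS1] and Hesse and Neamţu [HN1] construct random dynamical systems when $G$ gains regularity. In [HN1], $G$ must take values in $\mathcal L(U,D((-A)^\beta))$ with $\beta>1/4$.
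- **Coefficients acting on a scale.** The local theories of [GH, GHN], and the global theorem of [HN2] for finite-dimensional noise, require $G$ to be smooth on several spaces of a scale associated with $A$.
- **The case $A=0$.** Ledoux, Lyons and Qian [LLQ] obtain flows for Banach-valued noise under their exactness condition. In the notation below, this is $\varepsilon_m=O(2^{-cm})$ for some $c>0$. Dereich [D] gives another sufficient criterion.

Esquivel and Weber [EW] recently constructed a flow for the one-dimensional Allen–Cahn equation with multiplicative space-time white noise. Such singular equations, and coefficients that lose derivatives, lie outside the admissible class.

### New results

Let $\mathcal T=U\hat\otimes_\pi U$ be the projective tensor product, and let $\xi_i,\eta_i$ be independent copies of $W_1$. Put
$$
\varepsilon_m=2^{-m}\,\mathbb E\Big|\sum_{i=1}^{2^m}\xi_i\otimes\eta_i\Big|_{\mathcal T},\qquad m\ge0.
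$$
Call (1) **regular** if mild solutions $u^x$, $x\in E$, can be chosen so that almost surely $x\mapsto u_1^x$ is bounded on some neighbourhood of $0$. The neighbourhood may be random.

**Theorem 1.** *The following are equivalent.*

*(a) $\sum_m\varepsilon_m<\infty$.*

*(b) Every admissible equation driven by $W$ generates a random dynamical system.*

*(c) Every admissible equation driven by $W$ is regular.*

*Under (a), one set $\Omega_0$ serves for all $(E,A,F,G)$. The maps $\varphi(t,\omega,\cdot)$ are Lipschitz on bounded sets and have linear growth, locally uniformly in $t$. If the semigroup is compact, they are compact for $t>0$.*

**Theorem 2.** *Let $U$ be a Hilbert space, and let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of the covariance $Q$ of $W_1$. Then (a) is equivalent to*
$$
\sum_k\lambda_k\log k<\infty. \tag{3}
$$
*If (3) fails, there is a non-regular equation in which $E$ is a Hilbert space, $A$ is negative and self-adjoint with compact resolvent, $F=0$, and $G\in C_b^\infty$.*

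Condition (3) is equivalent to $\operatorname{Tr}Q\log(1/Q)<\infty$. For one direction use $k\lambda_k\le\operatorname{Tr}Q$. For the other, treat the indices with $\lambda_k<k^{-2}$ separately.

Condition (a) always holds for finite-dimensional noise. Even in that case, Theorem 1 removes the smoothing and scale hypotheses above.

### Method

The guiding idea is that of Inahama and Suzaki [IS], who constructed stochastic flows on foliated spaces, where Kolmogorov's criterion also fails. Probability is used once, to lift the noise to a rough path. Dependence on the initial point and on the coefficients is then deterministic.

We use a larger lift than the Brownian rough path. We expand every analytic semigroup in one fixed family of scalar kernels, with bounded operator coefficients, and lift the convolutions of $W$ with these kernels. Areas of Ornstein–Uhlenbeck processes were previously studied, under smoothing assumptions, in [GLS2].

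We also use Gubinelli's controlled paths [G] and dyadic approximation as in [LLQ]. Lemma 5 is a controlled form of Hölder maximal regularity [L], in the spirit of the Schauder estimates of [H].

Throughout, $f_{s,t}=f_t-f_s$ for a path $f$.

## 2. Gaussian estimates

For $f\in L^2(\mathbb R)$, the vector $W(f)=\int f\,dW$ has the law of $\|f\|_2W_1$. Orthogonal functions give independent vectors. The dual of $\mathcal T$ consists of the bounded bilinear forms on $U$. Fix a countable symmetric subset $\mathscr B$ of its unit ball that contains $0$ and norms $\mathcal T$.

We use vector-valued hypercontractivity [PG, §3.2]. If $Y$ is an $L^2$-limit of Banach-valued polynomials of degree at most two in jointly Gaussian variables, then
$$
\|Y\|_{L^p}\le C_p\,\mathbb E|Y|\qquad(1\le p<\infty), \tag{4}
$$
where $C_p$ depends only on $p$. For real variables $\zeta_n$ of this kind, (4) in $\ell^\infty_n$ and the Paley–Zygmund inequality give
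$$
\mathbb E\sup_n|\zeta_n|=\infty\quad\Longrightarrow\quad\mathbb P\big(\sup_n|\zeta_n|=\infty\big)>0. \tag{5}
$$

Put $\tilde\varepsilon_m=\sum_{l\le m}2^{(l-m)/2}\varepsilon_l$. Condition (a) implies $\sum_m\tilde\varepsilon_m<\infty$.

**Lemma 3.** *Let $f_i,g_i\in L^2(\mathbb R)$, $1\le i\le2^m$, satisfy $\|f_i\|_2\le a$, $\|g_i\|_2\le b$ and $f_i\perp g_i$. Suppose that the $g_i$ are pairwise orthogonal. Then*
$$
\Big\|\sum_iW(f_i)\otimes W(g_i)\Big\|_{L^p(\Omega;\mathcal T)}\le C_p\,ab\,2^m\tilde\varepsilon_m.
$$

*Proof.* Let $W'$ be an independent copy of $W$. Then $W^\pm=(W\pm W')/\sqrt2$ are independent copies of $W$. Since $f_i\perp g_i$,
$$
\mathbb E[W^+(f_i)\otimes W^-(g_i)\mid W]=\tfrac12W(f_i)\otimes W(g_i).
$$
By Jensen's inequality, it suffices to estimate $\sum_iW^+(f_i)\otimes W^-(g_i)$.

Let $s_1\ge s_2\ge\cdots$ be the singular values of $\sum_if_i\otimes g_i$. The last sum has the law of $\sum_{n\le2^m}s_n\xi_n\otimes\eta_n$. Orthogonality of the $g_i$ gives $\sum s_n^2\le2^ma^2b^2$, so $s_n\le ab(2^m/n)^{1/2}$.

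The terms $\xi_n\otimes\eta_n$ are independent and symmetric. By the contraction principle and (4), the block $2^l\le n<2^{l+1}$ has $L^p$-norm at most $C_p\,ab\,2^{(m-l)/2}\,2^l\varepsilon_l$. Sum over $l\le m$. ∎

## 3. One lift for all analytic semigroups

Assume (a) in Sections 3–5.

### The lift

For $\nu=(m,n)\in\Lambda=\mathbb N_0\times\mathbb N$, define
$$
\psi_\nu(h)=n^{-3}\sin(\pi n2^{m-1}h)\,\mathbf 1_{[0,2^{1-m}]}(h).
$$
These functions are Lipschitz on $\mathbb R$. They satisfy $|\psi_\nu'|\le Cn^{-2}2^m$ and
$$
\|\psi_\nu(\cdot+h)-\psi_\nu\|_2\le Cn^{-2}\min(2^{-m/2},h2^{m/2}).
$$
Hence, for $h>0$,
$$
\sum_\nu|\psi_\nu'(h)|\le\frac Ch\ \ \text{a.e.},\qquad \sum_\nu\|\psi_\nu(\cdot+h)-\psi_\nu\|_2\le C\sqrt h. \tag{6}
$$

For every $\omega\in\Omega$, set
$$
X_t(\nu)=-\int_0^2\psi_\nu'(h)W_{t-h,t}\,dh.
$$
By (6), $X$ is a continuous path in $\ell^1(\Lambda;U)$. It satisfies $X_{s+t}=X_t\circ\theta_s$. Integration by parts gives $X_t(\nu)=W(\psi_\nu(t-\cdot))$ almost surely.

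**Proposition 4.** *There are a shift-invariant set $\Omega_0$ of full measure and $\ell^1(\Lambda;\mathcal T)$-valued random variables $\mathbb X_{s,t}$, $s\le t$, such that on $\Omega_0$*
$$
\mathbb X_{s,t}-\mathbb X_{s,r}-\mathbb X_{r,t}=X_{s,r}\otimes W_{r,t}\quad(s\le r\le t),\qquad \mathbb X_{s+a,t+a}=\mathbb X_{s,t}\circ\theta_a\quad(a\in\mathbb R). \tag{7}
$$
*For each $\omega\in\Omega_0$ and each compact interval, there is $N<\infty$ such that on this interval*
$$
|W_{s,t}|+|X_{s,t}|\le N(t-s)^\alpha,\qquad|\mathbb X_{s,t}|\le N(t-s)^{2\alpha}. \tag{8}
$$
*Moreover, $\mathbb X_{s,t}$ is $\mathcal F_t$-measurable, $\mathbb E[\mathbb X_{s,t}\mid\mathcal F_s]=0$, and $\|\mathbb X_{s,t}\|_{L^p}\le C_p(t-s)$.*

*Proof.* Divide $[s,t]$ into $2^l$ equal intervals $[t_i,t_{i+1}]$, and put $\mathbb X^l=\sum_iX_{s,t_i}\otimes W_{t_i,t_{i+1}}$. Then $\mathbb X^0=0$. With $h=2^{-l-1}(t-s)$,
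$$
\mathbb X^{l+1}-\mathbb X^l=\sum_iX_{t_i,t_i+h}\otimes W_{t_i+h,t_{i+1}}.
$$
Lemma 3 applies to each component $\nu$, since the kernel of $X_{t_i,t_i+h}(\nu)$ vanishes after $t_i+h$. Summing over $\nu$ and using (6),
$$
\|\mathbb X^{l+1}-\mathbb X^l\|_{L^p}\le C_p\,h\,2^l\tilde\varepsilon_l\le C_p(t-s)\tilde\varepsilon_l.
$$
Thus $\mathbb X^l$ converges in every $L^p$, and its limit $\mathbb X_{s,t}$ has the last three properties in the statement. Also, $\|X_{s,t}\|_{L^p}\le C_p\sqrt{t-s}$ by (6).

For $\beta\in\mathscr B$, the variable $\beta(\mathbb X_{s,t}(\nu))$ is the scalar Itô integral $\int_s^t\beta(X_{s,r}(\nu),dW_r)$. This proves the first identity in (7) almost surely for fixed times. The second holds almost surely for fixed times by construction.

The Kolmogorov argument for rough paths [FH, Theorem 3.1] uses only these moment bounds and the first identity in (7). It gives a continuous modification that almost surely satisfies this identity for all times, together with (8).

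It remains to make the shift identity hold for all $a$ simultaneously, as in [BRS]. The quantity $\mathbb X_{s,t}+X_s\otimes W_{s,t}$ is additive. It is therefore the increment of a continuous process $J$ with $J_0=0$. For each $a$, almost surely,
$$
J_{a+t}=J_a+J_t\circ\theta_a\qquad\text{for all }t.
$$
The Arnold–Scheutzow perfection theorem [AS; A, Theorem 1.3.2] applies to such a continuous process with values in a second countable Hausdorff group. It gives an indistinguishable continuous measurable version for which the identity holds for all $a,t,\omega$. Our group is the separable Banach space $\ell^1(\Lambda;\mathcal T)$.

Using this version, redefine $\mathbb X_{s,t}=J_{s,t}-X_s\otimes W_{s,t}$. Let $\Omega_0$ be the set on which (8) holds on every compact interval. ∎

### Expansion of the semigroup

Now fix an admissible equation. Choose a smooth function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[3/2,\infty)$. Put $k(h)=-\frac d{dh}(\chi(h)S_h)$. Analyticity gives $|h^jS_h^{(j)}|\le C_j$ for $0<h\le2$. Therefore
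$$
|k(h)|\le\frac Ch,\qquad|k(h)-k(h+\delta)|\le\frac{C\delta}{h(h+\delta)},\qquad\int_\delta^\infty k(h)\,dh=S_\delta\quad(0<\delta\le1). \tag{9}
$$
For an $E$-valued Hölder path $f$, write
$$
(\mathcal Kf)_t=\int_0^2k(h)f_{t-h,t}\,dh.
$$

The functions $\Phi_m(v)=(\chi(v)-\chi(2v))S_{2^{-m}v}$ are supported in $[1/2,3/2]$ and are bounded in $C^3([0,2];\mathcal L(E))$, uniformly in $m$. Their sine series on $[0,2]$ are thus
$$
\Phi_m(v)=\sum_{n\ge1}n^{-3}C_{(m,n)}\sin(\pi nv/2),\qquad\sup_\nu|C_\nu|_{\mathcal L(E)}<\infty.
$$
Since $\chi(h)S_h=\sum_m\Phi_m(2^mh)$, termwise differentiation gives $k=-\sum_\nu\psi_\nu'C_\nu$ almost everywhere. By (6) and dominated convergence,
$$
Z_tg:=(\mathcal K(gW))_t=\sum_\nu C_\nu\,g\,X_t(\nu),\qquad g\in L. \tag{10}
$$
So $Z$ is locally $\alpha$-Hölder with values in $\mathcal L(L,E)$.

Let $\mathcal P=\ell^\infty(\Lambda;\mathcal L(U,L))$, and recall that $\mathcal L(U,L)=\mathcal L(\mathcal T,E)$. For $y'\in\mathcal P$, summation over $\nu$ defines bounded pairings $y'X_{s,t}\in L$ and $y'\mathbb X_{s,t}\in E$. For $B\in\mathcal L(E,L)$ and $g\in L$, put $B\star g=(BC_\nu g)_\nu\in\mathcal P$. Then
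$$
|B\star g|\le C|B||g|,\qquad(B\star g)X_{s,t}=B(Z_{s,t}g). \tag{11}
$$
Here the semigroup acts between $B$ and $g$. We never need to commute it with either.

## 4. The deterministic equation

Fix $\omega\in\Omega_0$ and a horizon $H$. Choose $N\ge1$ so that (8) and $|Z_{s,t}|\le N(t-s)^\alpha$ hold on $[-2,H]$. Constants may depend on $N$ and on the equation. We state estimates on $[0,T]$ with $T\le1$. After translation, they hold with the same constants on every $[a,a+T]\subset[0,H]$.

The path $S_tx$ need not be Hölder at $0$, so we use weighted norms. For a two-parameter function $R$ and a path $f$, set
$$
[R]_\gamma=\sup_{0\le s<t\le T}\Big(\frac t{t-s}\Big)^\gamma|R_{s,t}|,\qquad\langle f\rangle=\|f\|_\infty+[f]_\alpha.
$$
Let $\mathcal D[0,T]$ be the Banach space of continuous pairs $\mathbf u=(u,u'):[0,T]\to E\times L$ for which
$$
\mathsf p(\mathbf u)=\|u\|_\infty+[R^u]_{2\alpha},\qquad\mathsf q(\mathbf u)=\langle u'\rangle
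$$
are finite, where $R^u_{s,t}=u_{s,t}-Z_{s,t}u_s'$. Write $\|\mathbf u\|=\mathsf p(\mathbf u)+\mathsf q(\mathbf u)$. Then
$$
\langle u\rangle\le\mathsf p(\mathbf u)+NT^\alpha\mathsf q(\mathbf u). \tag{12}
$$

For an $\alpha$-Hölder path $M$, integration by parts shows that the improper Riemann–Stieltjes integral
$$
\int_a^tS_{t-r}\,dM_r:=\lim_{\delta\downarrow0}\int_a^{t-\delta}S_{t-r}\,dM_r=S_{t-a}M_{a,t}-\int_0^{t-a}AS_hM_{t-h,t}\,dh \tag{13}
$$
exists. For $a<b<t$, it satisfies
$$
\int_a^tS_{t-r}\,dM_r=S_{t-b}\int_a^bS_{b-r}\,dM_r+\int_b^tS_{t-r}\,dM_r. \tag{14}
$$

**Lemma 5.** *Let $f,y,y'$ be continuous paths in $E,L,\mathcal P$, respectively. Put $R^y_{s,t}=y_{s,t}-y_s'X_{s,t}$, and suppose that*
$$
K:=\|f\|_\infty+\langle y\rangle+\langle y'\rangle+[R^y]_{2\alpha}<\infty.
$$
*There is a unique $\alpha$-Hölder path $M$ with $M_0=0$ such that, for $0<s<t\le T$,*
$$
M_{s,t}=\int_s^tf_r\,dr+\lim_{|\pi|\to0}\sum_{[a,b]\in\pi}\big(y_aW_{a,b}+y_a'\mathbb X_{a,b}\big), \tag{15}
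$$
*where $\pi$ runs over partitions of $[s,t]$. The path $v_t=\int_0^tS_{t-r}\,dM_r$ is continuous, depends linearly on $(f,y,y')$, and satisfies*
$$
\mathsf p(v,y)\le CT^\alpha K.
$$

*Proof.* **The integral.** Put $\Xi_{a,b}=y_aW_{a,b}+y_a'\mathbb X_{a,b}$. By (7),
$$
\Xi_{a,c}-\Xi_{a,b}-\Xi_{b,c}=-R^y_{a,b}W_{b,c}-y'_{a,b}\mathbb X_{b,c}.
$$
For $0<s\le a<b<c$, the norm of this expression is at most $CKs^{-2\alpha}(c-a)^{3\alpha}$. Since $3\alpha>1$, the sewing lemma [FH, Lemma 4.2] shows that the limit in (15) exists and is additive. It differs from $\Xi_{s,t}$ by at most $CKs^{-2\alpha}(t-s)^{3\alpha}$. For $t\le2s$, we obtain
$$
|M_{s,t}|\le CK(t-s)^\alpha,\qquad|M_{s,t}-y_sW_{s,t}|\le CKt^{-\alpha}(t-s)^{2\alpha}. \tag{16}
$$
Summing the first estimate over the intervals $[2^{-j-1}t,2^{-j}t]\cap[s,t]$ extends $M$ to $0$ and proves that estimate for all $0\le s<t$. When $t>2s$, the second estimate follows from the first. Thus (16) holds for all $0\le s<t\le T$.

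**The convolution.** Extend $M$ by zero to negative times. By (9) and (13), $v=\mathcal KM$ and $|v_t|\le CKt^\alpha$. Continuity follows by dominated convergence. It remains to prove that
$$
|v_{s,t}-Z_{s,t}y_s|\le CKt^{-\alpha}\delta^{2\alpha},\qquad\delta=t-s. \tag{17}
$$
For $t>2s$, this follows from the bounds on $v$ and $Z$.

Suppose that $t\le2s$, and define
$$
e_r=M_r-M_s-y_s(W_r-W_s),\qquad-2\le r\le t.
$$
By (10), the expression to be estimated in (17) is $(\mathcal Ke)_{s,t}$. We claim that
$$
|e_{t-h,t}|\le CKt^{-\alpha}\delta^\alpha h^\alpha\quad(0<h\le\delta),\qquad|e_{s-h}|\le CKt^{-\alpha}h^{2\alpha}\quad(0<h\le2). \tag{18}
$$
The first bound follows from (16) and $|y_{s,t-h}|\le K(\delta/s)^\alpha$. For $h\le s$, the second follows from (16) and $|y_{s-h,s}|\le K(h/s)^\alpha$. For $h>s$, use $|e_{s-h}|\le CKh^\alpha\le CKs^{-\alpha}h^{2\alpha}$.

Since $e_s=0$, splitting the integral $(\mathcal Ke)_t$ at $h=\delta$ gives
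$$
(\mathcal Ke)_{s,t}=S_\delta e_t+\int_0^\delta k(h)e_{t-h,t}\,dh+\int_0^2\big(k(h)-k(h+\delta)\big)e_{s-h}\,dh.
$$
By (9) and (18), its norm is at most
$$
CKt^{-\alpha}\Big(\delta^{2\alpha}+\delta^\alpha\int_0^\delta h^{\alpha-1}\,dh+\int_0^\infty\frac{\delta h^{2\alpha-1}}{h+\delta}\,dh\Big).
$$
Since $0<2\alpha<1$, this is at most $CKt^{-\alpha}\delta^{2\alpha}$. ∎

For $\mathbf u\in\mathcal D[0,T]$, take
$$
f=F(u),\qquad y=G(u),\qquad y'=DG(u)\star u'. \tag{19}
$$
By (11) and Taylor's formula,
$$
R^y_{s,t}=DG(u_s)R^u_{s,t}+\int_0^1(1-z)D^2G(u_s+zu_{s,t})(u_{s,t},u_{s,t})\,dz. \tag{20}
$$
Thus Lemma 5 applies, and we may define $\Gamma_x\mathbf u=(S_\cdot x+v,\,G(u))$.

A **pathwise solution** on $[a,b]$ is a path $u$ such that $(u,G(u))\in\mathcal D[a,b]$ and
$$
u_t=S_{t-a}u_a+\int_a^tS_{t-r}\,dM_r.
$$
Here the weights are measured from $a$, and $M$ is given by (15) and (19). The construction of $M$ works on intervals of any length. By (14), restrictions of pathwise solutions are pathwise solutions.

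**Proposition 6.** *For every $x\in E$, there is a unique path starting at $x$ that is a pathwise solution on every $[0,H]$. It satisfies $\sup_{t\le H}|u_t|\le C(1+|x|)$. The map $x\mapsto u\in C([0,H];E)$ is Lipschitz on bounded sets.*

*Proof.* **Step 1: estimates for $\Gamma$.** For $t\le2s$, analyticity gives $|S_t-S_s|\le C(t-s)/t$. For $t>2s$, the same bound follows from boundedness. Hence $\mathsf p(S_\cdot x,0)\le C_0|x|$.

Let $\|\mathbf u\|,\|\bar{\mathbf u}\|\le R$. The norm $\langle\cdot\rangle$ is submultiplicative, and $DG$ and $D^2G$ are bounded and Lipschitz. The mean value formula therefore gives
$$
\langle G(u)-G(\bar u)\rangle+\langle DG(u)-DG(\bar u)\rangle\le C_R\langle u-\bar u\rangle.
$$
Subtracting the identities (20) gives $[R^y-R^{\bar y}]_{2\alpha}\le C_R\|\mathbf u-\bar{\mathbf u}\|$. So the difference of the two triples (19) has $K\le C_R\|\mathbf u-\bar{\mathbf u}\|$. By Lemma 5 and (12),
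$$
\begin{aligned}
\mathsf p(\Gamma_x\mathbf u-\Gamma_{\bar x}\bar{\mathbf u})&\le C_0|x-\bar x|+C_RT^\alpha\|\mathbf u-\bar{\mathbf u}\|,\\
\mathsf q(\Gamma_x\mathbf u-\Gamma_{\bar x}\bar{\mathbf u})&\le C_R(\mathsf p+T^\alpha\mathsf q)(\mathbf u-\bar{\mathbf u}).
\end{aligned}
$$
In the equivalent norm $\mathsf d=\mathsf p+T^{\alpha/2}\mathsf q$, these imply
$$
\mathsf d(\Gamma_x\mathbf u-\Gamma_{\bar x}\bar{\mathbf u})\le C_0|x-\bar x|+C_RT^{\alpha/2}\,\mathsf d(\mathbf u-\bar{\mathbf u}). \tag{21}
$$
Similarly, with $C_0$ independent of $R$,
$$
\mathsf p(\Gamma_x\mathbf u)\le C_0|x|+C_RT^\alpha,\qquad\mathsf q(\Gamma_x\mathbf u)\le C_0\big(1+\mathsf p(\mathbf u)+NT^\alpha\mathsf q(\mathbf u)\big). \tag{22}
$$

**Step 2: local existence and uniqueness.** Put $R_1=C_0|x|+1$. For small $T$, (22) shows that $\Gamma_x$ preserves the closed set
$$
\{\mathsf p\le R_1,\ \mathsf q\le C_0(2+R_1)\}.
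$$
By (21), it is a contraction there. This gives a solution on an interval whose length depends only on $N$ and an upper bound for $|x|$.

The norms $\mathsf p,\mathsf q$ do not increase when $T$ decreases. Thus (21) shows that any two solutions with the same initial value agree for a short time. Restarting at the end of their maximal interval of agreement proves uniqueness.

**Step 3: a linear bound.** We use a rearrangement from [HN2]. Since $G$ is bounded or affine,
$$
|DG(\bar x)-DG(x)|\,|G(x)|\le C|\bar x-x|. \tag{23}
$$
For a solution we have $u'=G(u)$. Hence (23) gives $\langle y'\rangle\le C(1+\langle u\rangle)$. Moreover,
$$
R^y_{s,t}=\int_0^1DG(u_s+zu_{s,t})R^u_{s,t}\,dz+\int_0^1\big(DG(u_s+zu_{s,t})-DG(u_s)\big)Z_{s,t}G(u_s)\,dz.
$$
By (23), $|R^y_{s,t}|\le C|R^u_{s,t}|+C(t-s)^\alpha|u_{s,t}|$. It follows that $K\le C(1+\|\mathbf u\|)$, and so
$$
\mathsf p(\mathbf u)\le C_0|x|+CT^\alpha(1+\|\mathbf u\|).
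$$
Combine this with the second inequality in (22). We obtain $T_*>0$, independent of the initial value, such that every solution on $[a,a+T]\subset[0,H]$ with $T\le T_*$ satisfies
$$
\|\mathbf u\|\le C(1+|u_a|),\qquad|u_{a+T}-S_Tu_a|\le CT^\alpha(1+|u_a|). \tag{24}
$$

**Step 4: continuation.** Suppose that the maximal existence time $t_*$ is finite, and take $H=t_*+1$. Iterating (24) shows that $u$ is bounded on $[0,t_*)$. By Step 2, we can start a solution from $u_a$, for some $a<t_*$, that extends beyond $t_*$. The two solutions agree on their overlap.

Choose $a<b<c<t_*$. The glued path satisfies the bounds defining $\mathcal D$ for pairs $s<t$ with $t\le c$, by the first solution. It satisfies them for pairs with $s\ge b$, by the second. All other pairs have $t-s\ge c-b$, so boundedness suffices. By (14), the glued path is a solution. This contradicts maximality.

Iterating (24) gives linear growth. For initial values in a bounded set, it also bounds $\|\mathbf u\|$ uniformly on all short subintervals of $[0,H]$. Iterating (21) over these subintervals gives the Lipschitz bound. ∎

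## 5. Proof that (a) implies (b)

Let $\varphi(t,\omega,x)$ be the pathwise solution. The increments of $W,X,Z$ and the variables $\mathbb X$ are shift-equivariant on $\Omega_0$. Restriction and uniqueness therefore give the cocycle identity for every $\omega\in\Omega_0$. Proposition 6 gives continuity and the stated bounds. The set $\Omega_0$ was chosen before the equation.

Each Picard iterate starting from $0$ is built from $x$ and $(W,X,\mathbb X)$ by continuous maps and limits of Riemann sums. On a set where $N$ and $|x|$ are bounded by a given integer, one fixed step size suffices to reach $H$. Hence $\varphi$ is jointly measurable. Taking $H=t$ shows that $u_t=\varphi(t,\cdot,x)$ is $\mathcal F_t$-measurable.

We next verify (2). Fix $\ell\in E^*$ and $0<s<t$, and take deterministic partitions in (15). For each $R$, the variables
$$
\mathbf 1_{\{|u_a|\le R\}}\,\ell(y_a'\mathbb X_{a,b}),\qquad[a,b]\in\pi,
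$$
are martingale differences. By Proposition 4, their $L^2$-norms are at most $C_R(b-a)$, with a deterministic constant. Their sum thus tends to zero in $L^2$. Letting $R\to\infty$ shows that the second-order terms in (15), tested against $\ell$, vanish in probability. The first-order terms converge to the Itô integral. Thus
$$
\ell(M_{s,t})=\int_s^t\ell F(u_r)\,dr+\int_s^t\ell G(u_r)\,dW_r.
$$
By continuity, this also holds for $s=0$.

Apply this identity with the functionals $\ell S_{t-a}$ to the Riemann sums $\sum\ell S_{t-a}M_{a,b}$ on $[0,t-\delta]$. Let the mesh tend to zero, and then let $\delta\downarrow0$. By (13), we obtain (2).

Finally, suppose that $S$ is compact and $t>0$. By (24), $\varphi(t,\omega,\cdot)$ is the limit as $h\downarrow0$ of the compact maps $S_h\varphi(t-h,\omega,\cdot)$, uniformly on bounded sets. It is therefore compact.

This proves (a)⇒(b) and the additional assertions. The implication (b)⇒(c) is immediate.

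## 6. Proof that (c) implies (a)

Put $\kappa(r)=e^{-r}-e^{-2r}$. For $\beta\in\mathscr B$, define
$$
I_m(\beta)=\int_0^1\beta\Big(\int_0^r\kappa(2^m(r-q))\,dW_q,\ dW_r\Big),\qquad Y_m=\sup_{\beta\in\mathscr B}I_m(\beta).
$$
Since $\mathscr B$ is symmetric, $Y_m=\sup_\beta|I_m(\beta)|$.

**Lemma 7.** *There is $c>0$ such that $\mathbb EY_m\ge c\,\varepsilon_{m-1}$ for all $m\ge1$.*

*Proof.* Let $n=2^{m-1}$. Divide $[0,1]$ into consecutive intervals $D_1,D_1',\dots,D_n,D_n'$ of length $2^{-m}$. For signs $\sigma_0,\dots,\sigma_n$, multiply $dW$ by $\sigma_i$ on $D_i$ and by $\sigma_0\sigma_i$ on $D_i'$. The resulting process $W^\sigma$ has the law of $W$.

Average $\sigma_0I_m(\beta)(W^\sigma)$ over all signs. Only the rectangles $D_i\times D_i'$ survive, leaving
$$
\sum_i\int_{D_i'}\beta\Big(\int_{D_i}\kappa(2^m(r-q))\,dW_q,\ dW_r\Big).
$$
Its conditional expectation, given the increments $W(D_i),W(D_i')$, is
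$$
c_0\sum_i\beta(W(D_i),W(D_i')),\qquad c_0=\int_1^2\!\!\int_0^1\kappa(r-q)\,dq\,dr>0.
$$
Take suprema over $\beta$. Jensen's inequality and Brownian scaling give
$$
\mathbb EY_m\ge c_0\,\mathbb E\Big|\sum_iW(D_i)\otimes W(D_i')\Big|_{\mathcal T}=\frac{c_0}2\varepsilon_{m-1}.\qquad∎
$$

Assume that $\sum\varepsilon_m=\infty$. Enumerate all finitely supported sequences in $\mathscr B$ as $(\beta_m^n)_{m\ge0}$, $n\in\mathbb N$. Put $\zeta_n=\sum_mI_m(\beta_m^n)$. Then $\sup_n|\zeta_n|=\sum_mY_m$. By Lemma 7 and (5),
$$
\mathbb P\big(\sup_n|\zeta_n|=\infty\big)>0. \tag{25}
$$

We now build one linear equation that produces all the $\zeta_n$. Its semigroup is a multiplier for a conditional decomposition, a device familiar from [BC].

Let $V\subset U^*$ be the closed span of the functionals $\beta(w,\cdot)$, where $\beta\in\mathscr B$ and $w\in U$. This space is separable. So is the space $c(V)$ of convergent sequences $(v_j)_{j\ge0}$ with the supremum norm. On its complexification, define
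$$
(P_zv)_j=\sum_{m<j}\kappa(2^mz)v_m+e^{-2^jz}v_j,\qquad\operatorname{Re}z>0.
$$
This operator multiplies the increment $v_m-v_{m-1}$ by $e^{-2^mz}$, where $v_{-1}=0$. Hence $P_zP_{z'}=P_{z+z'}$. Also,
$$
|P_z|\le1+\sum_m|\kappa(2^mz)|\le1+\int_0^\infty|z|e^{-r\operatorname{Re}z}\,dr=1+\frac{|z|}{\operatorname{Re}z}.
$$
Eventually constant sequences are dense, and their orbits are entire. Thus $P$ is an analytic $C_0$-semigroup. Call its generator $A_0$.

Define $g_n:U\to c(V)$ by $g_nw=(\beta_m^n(w,\cdot))_m$, so that $|g_n|\le1$. On
$$
E=\ell^2\big(\mathbb N;\ \mathbb R\oplus c(V)\oplus\mathbb R\big),
$$
with coordinates $(a_n,b_n,c_n)$, consider
$$
da_n=0,\qquad db_n=A_0b_n\,dt+a_ng_n\,dW,\qquad dc_n=(\operatorname{Lim}b_n)(dW).
$$
Here $\operatorname{Lim}:c(V)\to V\subset U^*$ is the limit map. The diffusion coefficient is a bounded linear map $E\to\mathcal L(U,E)$, so the equation is admissible.

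Start with $a_n=\delta$ and all other coordinates zero. This initial value has norm $\delta$. Applying (2) to the three coordinates in turn shows that any mild solution satisfies
$$
\operatorname{Lim}b_n(r)=\delta\sum_m\beta_m^n\Big(\int_0^r\kappa(2^m(r-q))\,dW_q,\ \cdot\Big),\qquad c_n(1)=\delta\zeta_n.
$$
The last identity holds almost surely for all $n$ and all rational $\delta>0$ simultaneously. By (25), with positive probability the time-one map is unbounded on every neighbourhood of $0$. The equation is not regular. This completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 2

For Hilbert $U$, the projective norm is the trace norm $\|\cdot\|_1$. We use coordinates along orthonormal eigenvectors $e_k$ of $Q$.

### Condition (3) implies (a)

Put $\tau_j=\sum_{k\ge j}\lambda_k$ and $d=2^m$. The matrix $\Theta=\sum_{i\le d}\xi_i\otimes\eta_i$ satisfies $\mathbb E\Theta_{jk}^2=d\lambda_j\lambda_k$.

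For each $j\le d$, take the partial row $\{(j,k):k\ge j\}$ and the partial column $\{(k,j):k>j\}$. Each defines a matrix of rank at most one, with expected trace norm at most $(d\lambda_j\tau_j)^{1/2}$. What remains is the corner $j,k>d$. By the triangle inequality over $i$, its expected trace norm is at most $d\tau_{d+1}$. Therefore
$$
\varepsilon_m\le2^{1-m/2}\sum_{j\le2^m}\sqrt{\lambda_j\tau_j}+\tau_{2^m+1}.
$$
Summing over $m$ gives
$$
\sum_m\varepsilon_m\le C\sum_j\sqrt{\lambda_j\tau_j/j}+\sum_k\lambda_k(1+\log_2k).
$$
Since $\sum_j\tau_j/j\le\sum_k\lambda_k(1+\log k)$, condition (3) and the Cauchy–Schwarz inequality make the right side finite.

### The counterexample when (3) fails

We first need a matrix estimate. Let $\Sigma_1,\Sigma_2$ be independent $d\times d$ matrices with independent standard Gaussian entries. For a nonnegative diagonal matrix $\Delta$,
$$
\mathbb E\|\Sigma_1\Delta\Sigma_2^{\mathsf T}\|_1\ge\frac d3\operatorname{Tr}\Delta. \tag{26}
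$$
Indeed, put $B_i=(\Sigma_i^{\mathsf T}\Sigma_i)^{1/2}$. By polar decomposition, the trace norm equals $\|B_1\Delta B_2\|_1\ge\operatorname{Tr}(B_1\Delta B_2)$. Orthogonal invariance gives $\mathbb EB_i=aI$. Since $\mathbb E\operatorname{Tr}B_i^2=d^2$ and $\mathbb E\operatorname{Tr}B_i^4=d^2(2d+1)\le3d^3$, Hölder's inequality gives
$$
d^2\le(ad)^{2/3}(3d^3)^{1/3}.
$$
Thus $a^2\ge d/3$, and independence proves (26).

Let $w,\tilde w$ be independent standard Brownian motions in $\mathbb R^d$. The kernel $\mathbf 1_{\{q<r\}}$ on $[0,1]^2$ has singular values $s_n=1/(\pi(n-\frac12))$. Hence $\int_0^1w\otimes d\tilde w$ has the law of $\sum_ns_nz_n\otimes\tilde z_n$, where the vectors are independent and standard Gaussian. Condition on those with $n\le d$ and use (26):
$$
\mathbb E\Big\|\int_0^1w\otimes d\tilde w\Big\|_1\ge\frac{d\log d}{3\pi}. \tag{27}
$$

Enumerate as $\beta_n$ the finite rational matrices of operator norm at most one, viewed as bilinear forms on $U$. Put $\zeta_n=\int_0^1\beta_n(W_r,dW_r)$. Then $\sup_n|\zeta_n|$ is the supremum of the trace norms of the finite corners of the matrix $(\int_0^1W^j\,dW^k)_{j,k}$.

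For $d=2^m$, consider the block with rows $2d\le j<3d$ and columns $3d\le k<4d$. Different blocks have disjoint rows and disjoint columns. Thus $\sup_n|\zeta_n|$ dominates the sum of their trace norms. Within a block, the row and column processes are independent, and all their variance parameters are at least $\lambda_{4d}$. By (27),
$$
\mathbb E\sup_n|\zeta_n|\ge c\sum_mm\,2^m\lambda_{2^{m+2}}.
$$
If (3) fails, this series diverges by Cauchy condensation. By (5), $p_0:=\mathbb P(\sup_n|\zeta_n|=\infty)>0$.

Choose $0=n_0<n_1<\cdots$ such that $\mathbb P(\max_{n\le n_l}|\zeta_n|\ge e^{2l})\ge p_0/2$ for $l\ge1$. Put $\mu_n=l$ for $n_{l-1}<n\le n_l$. With probability at least $p_0/2$, infinitely many of these events occur, and then
$$
\sup_ne^{-\mu_n}|\zeta_n|=\infty. \tag{28}
$$

Let $U_n$ be a finite-dimensional coordinate subspace supporting $\beta_n$, with orthogonal projection $\Pi_n$. Take the Hilbert sum
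$$
E=\bigoplus_n(\mathbb R\oplus U_n\oplus\mathbb R),
$$
and let $A=-\mu_n$ on the $n$th summand. Then $A$ is negative and self-adjoint with compact resolvent. With the cutoff $\chi$ from Section 3, define
$$
G(a,b,c)w=\chi(|a|^2+|b|^2)\,\big(0,\ a_n\Pi_nw,\ \beta_n(b_n,w)\big)_n.
$$
This map depends only on $(a,b)$. It is a bounded linear map multiplied by a smooth cutoff, so $G\in C_b^\infty(E;\mathcal L(U,E))$.

Start with $a_n=\delta<1$ and all other coordinates zero. Until $\delta^2(1+|W_t|^2)$ first reaches $1$, the unique solution has $n$th component
$$
\delta e^{-\mu_nt}\Big(1,\ \Pi_nW_t,\ \int_0^t\beta_n(W_r,dW_r)\Big),
$$
and its other components vanish. This stopping time does not depend on $n$, and it exceeds $1$ when $\delta$ is small enough. So, almost surely, $c_n(1)=\delta e^{-\mu_n}\zeta_n$ for all $n$ and all sufficiently small rational $\delta$. By (28), the equation is not regular. By Theorem 1, (a) fails. ∎

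For example, take $\lambda_k=k^{-1}\log^{-\gamma}(k+1)$ with $\gamma>1$. Every admissible equation generates a random dynamical system exactly when $\gamma>2$. None of these noises is exact for the projective norm in the sense of [LLQ], because (26) gives $\varepsilon_m\ge2^m\lambda_{2^m}/3$.

## 8. An application and the role of analyticity

**Corollary 8.** *Let $D\subset\mathbb R^d$ be compact, and let $A$ generate an analytic $C_0$-semigroup on $C(D;\mathbb R^n)$. Let $f:\mathbb R^n\to\mathbb R^n$ be Lipschitz and $\sigma\in C_b^3(\mathbb R^n;\mathbb R^{n\times r})$. Let $W$ be a Wiener process in $C(D;\mathbb R^r)$ such that $W_1$ is almost surely $\gamma$-Hölder for some $\gamma>0$. Then*
$$
du=(Au+f(u))\,dt+\sigma(u)\,dW
$$
*generates a locally Lipschitz random dynamical system on $C(D;\mathbb R^n)$.*

*Proof.* The pointwise composition operators define an admissible equation, so it suffices to check (a).

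Choose points $x_1,\dots,x_J\in D$, with $J\le C\delta^{-d}$, and a partition of unity $(\phi_j)$ subordinate to the balls $B(x_j,\delta)$. Put $\Pi w=\sum_jw(x_j)\phi_j$. Fernique's theorem gives $\mathbb E|W_1-\Pi W_1|\le C\delta^\gamma$.

The tensor $\sum_{i\le2^m}\Pi\xi_i\otimes\Pi\eta_i$ is a combination of at most $CJ^2$ fixed tensors of norm at most one. Each coefficient has $L^2$-norm at most $C2^{m/2}$. Hence
$$
\varepsilon_m\le C\delta^\gamma+C\delta^{-2d}2^{-m/2}.
$$
Taking $\delta=2^{-m/(8d)}$ proves (a). ∎

For instance, the corollary applies to divergence-form elliptic operators with bounded measurable coefficients and Neumann conditions on a bounded Lipschitz domain [N], in any dimension.

**Analyticity cannot simply be dropped.** Let $w$ be a real Brownian motion. On $\ell^2(\mathbb N;\mathbb R\oplus\mathbb C)$, consider
$$
da_n=0,\qquad dc_n=2\pi in\,c_n\,dt+a_n\,dw.
$$
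The generator is skew-adjoint, and the diffusion coefficient is a bounded linear operator. Starting with $a_n=\delta$ and all other coordinates zero gives $c_n(1)=\delta\int_0^1e^{-2\pi inr}\,dw_r$. These integrals are independent, identically distributed, nondegenerate Gaussians. They are almost surely unbounded in $n$, so the equation is not regular.

In particular, Theorem 2.3 of the arXiv version of [GP] needs an additional hypothesis on $A$. It asserts that $du=Au\,dt+\sum_kB_ku\,dw_k$ has a flow for every $C_0$-generator when $\sum_k|B_k|<\infty$. Theorem 1 proves this conclusion for analytic semigroups, on any separable Banach space. To apply it, take $U=\ell^1$ and $W=(|B_k|w_k)_k$. Then $\mathcal T=\ell^1(\mathbb N^2)$ and $\varepsilon_m\le2^{-m/2}(\sum_k|B_k|)^2$.
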